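\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Su}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\Dk}{\mathcal D}
\newcommand{\Y}{\mathcal Y}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title[Sharp Area Bounds for Free Boundary Disks]{Sharp Area Bounds for Free Boundary Disks on Arbitrary Closed Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed hypersurface in the cylinder $\overline{B^2_R}\times\R^{n-2}$ supports a branched free boundary minimal disk of area at most $\pi R^2$ and Morse index at most $n-2$. Both bounds are sharp, and nothing is assumed about the curvature, volume or topology of the hypersurface. Corresponding results hold in the other space forms. For disks whose mean curvature and contact angle are prescribed by a $2$-form $\lambda\omega$, we bound the integral over $\lambda$ of the least area. This makes the Euclidean existence theorem of Gao and Zhu quantitative and removes its topological hypothesis.
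\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Backgrounds}

Courant and Davids \cite{CD} found free boundary minimal disks on closed surfaces of positive genus in $\R^3$ by minimization, and Struwe \cite{St84} treated spheres by a mountain pass argument. Ye \cite{Ye} and Fraser \cite{Fr} extended these results to Riemannian manifolds and to all codimensions; see also Lin--Sun--Zhou \cite{LSZ} and Laurain--Petrides \cite{LP}. Disks of constant mean curvature were obtained, for almost every value in a suitable range, by Struwe \cite{St88} and Cheng \cite{Ch}. Recently Gao and Zhu \cite{GZ} prescribed both the mean curvature and the contact angle by a $2$-form $\lambda\omega$. Under a barrier condition, they found a disk for almost every $\lambda$ on each closed hypersurface $\Su\subset\R^n$ with $\pi_{n-1}(\Su)\ne0$.

How large must such a disk be? The min-max constructions control it by the largest member of a sweepout made of single disks. For convex $\Su$, parallel plane sections provide a sweepout. In general a plane meets $\Su$ in arbitrarily many circles, nested to arbitrary depth, and the areas they enclose add up to an uncontrolled quantity. Almgren's theory \cite{Al} accepts disconnected slices, but it yields a stationary varifold with no control on its topology. The same is true of the estimates by filling functions of Nabutovsky--Rotman \cite{NR} and, in the free boundary case, Zhang--Zhu \cite{ZZ}. The sharp area inequalities of Fraser--Schoen \cite{FS11} and Brendle \cite{Br} are lower bounds in the round ball.

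Symplectic geometry suggests an answer. A closed Lagrangian submanifold of a symplectic cylinder of radius $R$ bounds a holomorphic disk of area at most $\pi R^2$, however complicated it is \cite{Gr85,Ck}. We show that the same bound holds for free boundary minimal disks on every closed hypersurface. To our knowledge this is new even for $2$-spheres in the unit ball of $\R^3$. The proof works in the setting of \cite{GZ}.

\subsection{Settings and Main Results}

All data are smooth. Let $(N,h)$ be a closed Riemannian manifold, $\K\subset N$ a closed embedded submanifold with $1\le\dim\K<\dim N$, and $D\subset\R^2$ the unit disk. Let $\omega$ be a $2$-form on $N$, and let $\norm{\cdot}$ denote the supremum of the comass. As in \cite{GZ}, we always assume
\begin{equation}\label{eq:comass}
\norm{\omega|_{T\K}}\le1 .
\end{equation}
Define $H$ by $\langle U,H(V,W)\rangle=d\omega(U,V,W)$. For $\lambda\in(0,1)$ put
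\[
E(u)=\frac12\int|\nabla u|^2,\qquad E^{\lambda\omega}(u)=E(u)+\lambda\int u^*\omega .
\]
A \emph{$\lambda H$-disk} is a nonconstant $C^2$ critical point of $E^{\lambda\omega}$ among maps $(\overline D,\partial D)\to(N,\K)$. It is a conformal branched immersion \cite[Lemma 2.1.1]{GZ}, its tension field is $\lambda H(u_{x^1},u_{x^2})$, and it satisfies the contact angle condition
\[
\langle u_r,V\rangle=\lambda\,\omega(u_\theta,V)\qquad\text{on }\partial D,\text{ for all }V\in T_u\K .
\]
A \emph{$\lambda H$-sphere} is a nonconstant $C^2$ critical point defined on $S^2$. The index is always the Morse index for $E^{\lambda\omega}$. For $\omega=0$ these are the free boundary minimal disks and the minimal spheres.

For a compact set $C\subset\R^2$, let $\widehat C$ be the union of $C$ and the bounded components of its complement.

\begin{defi}
A \emph{planar slicing} with $m\ge0$ parameters consists of a smooth map $F:\R^m\times\R^2\to N$ and a compact set $Z\subset F^{-1}(\K)$ such that $F_*:H_{m+1}(Z;\mathbb Z_2)\to H_{m+1}(\K;\mathbb Z_2)$ is not zero. Write $F_t=F(t,\cdot)$ and $Z_t=\{x:(t,x)\in Z\}$. For $\lambda\in[0,1)$ set
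\[
w_\lambda=\sup_{t,\,C}\ \int_{\widehat C}\big(|\partial_1F_t\wedge\partial_2F_t|+\lambda\,\omega(\partial_1F_t,\partial_2F_t)\big)\,dx,
\]
where $t\in\R^m$ and $C$ runs over the connected components of $Z_t$.
\end{defi}

Thus $w_0$ is the largest area enclosed by a \emph{single} component of a slice. Integrals of the function $A$ below are upper integrals, that is, integrals of its essentially smallest measurable majorant.

\begin{theorem}\label{thm:main}
Let $(F,Z)$ be a planar slicing with $m$ parameters.
\begin{enumerate}
\item For every $\lambda\in(0,1)$ with $\lambda\norm\omega<1$, there is a $\lambda H$-disk or a $\lambda H$-sphere $u$ of index at most $m$ with $E^{\lambda\omega}(u)\le w_\lambda$.
\item Let $A(\lambda)$ be the infimum of the areas of all $\lambda H$-disks and $\lambda H$-spheres of index at most $m$, with $A(\lambda)=\infty$ if there are none. Then, whatever the size of $\norm\omega$,
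\[
\int_0^1A(\lambda)\,d\lambda\le(m+4)\,(2+\norm\omega)\,w_0 .
\]
\end{enumerate}
\end{theorem}

Now let $\Su\subset\R^n$, $n\ge3$, be any closed hypersurface. Fix an orthogonal splitting $\R^n=\R^{n-2}\times\R^2$, and define $w_\lambda$ using $F=\mathrm{id}$ and $Z=\K=\Su$. Let $\Omega'$ be a smooth bounded strictly convex domain with $\Su\subset\overline{\Omega'}$. Let $\Lambda_2$ be the sum of the two smallest principal curvatures of $\partial\Omega'$. In the next theorem, $\norm\omega$ is taken over $\overline{\Omega'}$.

\begin{theorem}\label{thm:euclid}
Let $\omega$ be a $2$-form on $\R^n$ that satisfies \eqref{eq:comass} and $|H|<\min\Lambda_2$.
\begin{enumerate}
\item For every $\lambda\in(0,1)$ with $\lambda\norm\omega<1$, there is a $\lambda H$-disk $u$ in $\overline{\Omega'}$ of index at most $n-2$ with $E^{\lambda\omega}(u)\le w_\lambda$.
\item If $A(\lambda)$ is the infimum of the areas of the $\lambda H$-disks in $\overline{\Omega'}$ of index at most $n-2$, then
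\[
\int_0^1A(\lambda)\,d\lambda\le(n+2)\,(2+\norm\omega)\,w_0 .
\]
In particular, such a disk exists for almost every $\lambda\in(0,1)$.
\end{enumerate}
\end{theorem}

The last sentence is \cite[Theorem 1.2.2]{GZ} without the assumption $\pi_{n-1}(\Su)\neq0$. Taking $\omega=0$ gives the result announced above.

\begin{coro}\label{cor:min}
Let $\Su\subset\R^n$ be a closed hypersurface that lies in
\begin{enumerate}
\item the cylinder $\R^{n-2}\times\overline{B^2_R}$, or
\item a centrally symmetric convex body with the same volume as $B^n_R$.
\end{enumerate}
Then $\Su$ supports a free boundary minimal disk of index at most $n-2$ and area at most $\pi R^2$. In case \textup{(1)} the area can be taken less than $\pi R^2$, unless $\Su$ contains a circle $\{t\}\times\partial B_R^2$.
\end{coro}

\begin{coro}\label{cor:forms}
Let $\Su$ be a closed hypersurface in a closed geodesic ball of radius $R$, either in hyperbolic $n$-space or in the unit sphere $S^n$ with $R<\pi$. Then $\Su$ supports a free boundary minimal disk of index at most $n-2$ and of area at most $2\pi(\cosh R-1)$, respectively $2\pi(1-\cos R)$. In particular, every closed hypersurface of $S^n$ supports such a disk of area less than $4\pi$.
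\end{coro}

\subsection{Discussion of the Bounds}

The free boundary minimal disks in a round ball are the equatorial disks and their covers \cite{Ni,FS15}. They have area at least $\pi R^2$, and the constant normal fields show that their index is at least $n-2$. So both bounds in Corollary \ref{cor:min} are sharp. In $S^n$, the general existence theorems \cite{Fr,GZ} allow the min-max solution to be a sphere. The area bound is what excludes this in Corollary \ref{cor:forms}.

The results have limits. The disks may be branched and may cross $\Su$. The constants in the integral estimates are not claimed to be optimal, nor is the spherical bound for $R>\pi/2$. When $\lambda\norm\omega\ge1$, we obtain existence only for almost every $\lambda$.

\subsection{Outline of Proofs}

We do not build a sweepout. Instead we suppose that no small solution exists, and deduce that $F|_Z$ is homotopic to a map that is constant on each component of each slice. Such a map factors through an $m$-dimensional complex, which is impossible. This scheme of contradiction comes from Gromov \cite{Gr83} and Nabutovsky--Rotman \cite{NR}. There the constant grows with each dimension of the induction, and our main task is to avoid that loss.

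If there are no small solutions, then families of small disks can be contracted with almost no increase of area. We thicken each component of a slice to a union of grid squares, and give each square and each hole its own area allowance. The holes are contracted one at a time. Each stays attached to its neighbours by a strip of zero area, so no allowance is exceeded. When one connected planar set contains another, each hole of the smaller set is a disjoint union of squares and holes of the larger. Hence the allowances add up exactly, and contractions of nearby slices can be matched at no cost.

When the functional is not coercive, we increase $\lambda$ once for each dimension of the induction and use Struwe's monotonicity method \cite{St88}. The elliptic estimates and the blow-up analysis are quoted from \cite{GZ}.

\subsection{Organization}

Section \ref{sec:var} contains the variational tools. Section \ref{sec:crit} produces critical points from families that cannot be contracted. Section \ref{sec:top} is the topological part, and Section \ref{sec:proofs} proves the main results.

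\section{Variational Preliminaries}\label{sec:var}

\subsection{Notation and Conventions}

We embed $N$ isometrically in a Euclidean space and use the parameter $\mu=1/\lambda>1$. For a map $v$ from a planar set $B$ to $N$, put
\[
J(v)=|v_{x^1}\wedge v_{x^2}|,\qquad a_\mu(v)=\mu J(v)+\omega(v_{x^1},v_{x^2}),\qquad \A_\mu(v;B)=\int_Ba_\mu(v)\,dx .
\]
We call $\A_\mu$ the \emph{action}, and omit $B$ when it is the whole domain. The action is nondecreasing in $\mu$ and invariant under orientation preserving reparametrizations. It vanishes on maps that factor through an interval. By \eqref{eq:comass},
\begin{equation}\label{eq:pos}
a_\mu(v)\ge0\quad\text{if $v$ takes values in }\K .
\end{equation}

A continuous map between subsets of Euclidean spaces is \emph{piecewise $C^1$} if there are finitely many globally defined $C^1$ maps, its \emph{pieces}, such that at each point it agrees with one of them. This class contains the piecewise linear (PL) maps of compact polyhedra and is closed under composition and gluing. Its members are Lipschitz on compact convex sets.

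Let $I=[0,1]$. We identify $I^2$ with $\overline D$ by an orientation preserving homeomorphism that is piecewise $C^1$ together with its inverse. A \emph{disk} is a piecewise $C^1$ map $(I^2,\partial I^2)\to(N,\K)$, and $\Dk^r_\mu$ is the set of disks with $\A_\mu<r$. A \emph{family} of maps over a compact polyhedron is required to be piecewise $C^1$ jointly in the parameter and the variable.

\begin{defi}
A \emph{$j$-cell} is a family of disks over a $j$-simplex $\Delta$ whose members over $\partial\Delta$ are constant maps. Thus a $0$-cell is a single disk. A cell is \emph{compressible in $\Dk_\mu^r$} if it extends to a family over $\Delta\times I$ in $\Dk_\mu^r$ that is independent of time over $\partial\Delta$ and consists of constant maps over $\Delta\times\{1\}$.
\end{defi}

For $2<p<3$, let $X_p$ be the Banach manifold of $W^{1,p}$ maps $(\overline D,\partial D)\to(N,\K)$.

\begin{lemma}\label{lem:approx}
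Let $\mu>1$ and $r>0$.
\begin{enumerate}
\item A family of disks defines a continuous map into $X_p$.
\item A continuous map from a compact polyhedron to $X_p$ that sends a subpolyhedron to constant maps is a uniform limit of families with the same property. Two families that are sufficiently close are joined by a nearby family.
\item If $g$ is a family of disks and $\eta>0$, then $g$ is homotopic in $X_p$, through orientation preserving reparametrizations of its members, to a map $g'$ with $E(g'(y))\le\Area(g(y))+\eta$ for all $y$.
\item For small $\rho>0$, the set $\{\norm{\nabla u}_{L^p}\le\rho\}$ can be deformed into the constant maps within $\{\A_\mu<r\}\subset X_p$, keeping the constant maps fixed.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be the family and $y_i\to y$. The derivatives of two Lipschitz maps agree almost everywhere on the set where the maps agree. So for almost every $x$, the $x$-derivative of $v$ at $(y,x)$ and at each $(y_i,x)$ is that of every piece which agrees with $v$ there. A piece that agrees with $v$ at $(y_i,x)$ for infinitely many $i$ also does so at $(y,x)$. Hence the derivatives converge almost everywhere, and they are bounded.

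(2) Choose a metric $h'$ on $N$ for which $\K$ is totally geodesic. Triangulate the polyhedron finely. At each vertex choose a smooth element of $X_p$ close to the given map, keeping the constant maps. Over each simplex take the pointwise center of mass for $h'$, with barycentric weights \cite{Ka}. The center of mass depends smoothly on the weights and on the nearby points, and it lies in $\K$ if these points do. This gives the approximation. Pointwise $h'$-geodesics join two close families, and they join constant maps through constant maps.

(3) This is the usual conformal reparametrization, as in \cite{CM,LSZ}. The metrics $k_y=g(y)^*h+\delta|dx|^2$ are uniformly bounded and depend continuously on $y$ in $L^1$. Replace them by $\delta|dx|^2$ near $\partial D$ and mollify in $x$. We obtain smooth metrics $\tilde k_y$ with the same bounds, which converge to $k_y$ in $L^1$ uniformly in $y$. The energy of $g(y)$ with respect to $\tilde k_y$ is at most
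\[
\frac12\int_D\operatorname{tr}(\tilde k_y^{-1}k_y)\sqrt{\det\tilde k_y}\,dx\longrightarrow\int_D\sqrt{\det k_y}\,dx\le\Area(g(y))+C\sqrt\delta .
\]
Let $\beta_y$ be the Beltrami coefficient of $\tilde k_y$. It is smooth and has compact support in $D$. For $s\in I$, let $\phi_{y,s}$ be the diffeomorphism of $\overline D$ with coefficient $s\beta_y$ that fixes $0$ and $1$. It depends continuously on $(y,s)$ in $C^1$ \cite{AB,ES}. The homotopy is $g(y)\circ\phi_{y,s}^{-1}$.

(4) By Morrey's inequality, $u$ has small image. Contract it to $u(1)\in\K$ along $h'$-geodesics. This multiplies $|\nabla u|$ by at most a fixed constant.
\end{proof}

By (2), a cell is compressible in $\Dk_\mu^r$ as soon as it is homotopic to a map into the constants, relative to $\partial\Delta$, in the open set $\{\A_\mu<r\}\subset X_p$. The approximating family can be made independent of time over $\partial\Delta$ by composing it with a PL self-map of $\Delta\times I$. This map should fix $\Delta\times\{0\}$, collapse $\{y\}\times I$ to $(y,0)$ for $y\in\partial\Delta$, and send $\Delta\times\{1\}$ into $(\partial\Delta\times I)\cup(\Delta\times\{1\})$.

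\subsection{The Perturbed Functional}

Gao and Zhu \cite[Section 2.2]{GZ} construct a $2$-form $\omega_\K$ on $N$ with $\norm{\omega_\K}\le1$ that has the same restriction to $T\K$ as $\omega$. They use it in a perturbation of Sacks--Uhlenbeck type \cite{SU}. After multiplication by $\mu$, their functional on $X_p$ reads
\[
f_{\varepsilon,\mu}(u)=\mu E(u)+\int_Du^*\omega+\frac{\mu\,\varepsilon^{p-2}}p\int_D\Big(1+|\nabla u|^2+\frac2\mu\,\omega_\K(u_{x^1},u_{x^2})\Big)^{p/2}dx .
\]
It satisfies $f_{\varepsilon,\mu}\ge\A_\mu$, and its value on constant maps is $c_{\varepsilon,\mu}=\mu\pi\varepsilon^{p-2}/p$. If $\xi>2|\zeta|$, the derivative of $\mu(\xi+2\zeta/\mu)^{p/2}$ in $\mu$ is $(\xi+2\zeta/\mu)^{p/2-1}(\xi+(2-p)\zeta/\mu)>0$. Therefore
\begin{equation}\label{eq:mono}
f_{\varepsilon,\mu''}(u)-f_{\varepsilon,\mu'}(u)\ge(\mu''-\mu')E(u)\qquad\text{for }1<\mu'\le\mu''.
\end{equation}

We use the following three facts from \cite{GZ}, for $\mu>1$ and $\varepsilon\in(0,1)$.
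\begin{itemize}
\item[(F1)] The functional $f_{\varepsilon,\mu}$ is $C^2$ on the complete Finsler manifold $X_p$ and satisfies the Palais--Smale condition \cite[Section 2.2 and Proposition 2.4.1]{GZ}.
\item[(F2)] There are $\rho_0,\kappa_0>0$ such that $f_{\varepsilon,\mu}(u)\ge c_{\varepsilon,\mu}+\kappa_0\norm{\nabla u}_{L^p}^p$ whenever $\norm{\nabla u}_{L^p}\le\rho_0$ \cite[proof of Proposition 4.2.3(3)]{GZ}.
\item[(F3)] There is $p(\mu)>2$ such that the following holds for $2<p\le p(\mu)$. Let $\varepsilon_i\to0$, and let $u_i$ be nonconstant critical points of $f_{\varepsilon_i,\mu}$ of index at most $m$, with $E(u_i)$ and $f_{\varepsilon_i,\mu}(u_i)$ bounded above. Then a subsequence, composed with orientation preserving conformal embeddings, converges in $C^1_{\rm loc}$ away from at most one point to a $\lambda H$-disk or a $\lambda H$-sphere $u$ of index at most $m$.
\end{itemize}
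Fact (F3) is proved in \cite[Section 6.1, Steps 1--5]{GZ}. Those steps use only nonconstancy, the index bound, and bounds on the Dirichlet and perturbation terms. A bound on the perturbation term follows from our hypotheses. In (F3), Fatou's lemma gives, along the subsequence,
\begin{equation}\label{eq:fatou}
\Area(u)\le\liminf E(u_i),\qquad\text{and}\qquad\mu E^{\lambda\omega}(u)\le\liminf f_{\varepsilon_i,\mu}(u_i)\ \text{ if }\mu>\norm\omega .
\end{equation}

\subsection{A Deformation Lemma}

Critical points of high index can be bypassed; compare \cite{LS,CZ,GZ}. We need this principle inside a sublevel set, so we include a proof.

\begin{lemma}\label{lem:deform}
Let $f=f_{\varepsilon,\mu}$, let $c'<c$, and let $\Y\subset X_p$ be closed. Suppose that every critical point of $f$ in $\Y\cap\{f=c\}$ has index greater than $m$. Then there is $\theta>0$ with the following property. Let $\gamma:\Delta\to X_p$ be continuous, where $\Delta$ is a simplex of dimension at most $m$. Assume that $f\circ\gamma\le c+\theta$, and that $\gamma(y)\in\Y$ whenever $f(\gamma(y))\ge c$. Then $\gamma$ can be deformed into $\{f<c\}$ by a homotopy that is stationary where $f\circ\gamma\le c'$ and raises $f$ by as little as we wish.
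\end{lemma}

\begin{proof}
The critical set $\mathcal C$ at level $c$ is compact, and having index greater than $m$ is an open condition on it. Choose $d>0$ so that this condition holds on the set $\mathcal C'$ of points of $\mathcal C$ at distance at most $3d$ from $\Y$.

Around each point of $\mathcal C'$ choose a bi-Lipschitz chart onto a ball $B_{3\rho}$ of a Banach space, and a subspace $V$ of dimension $m+1$. Give $V$ a Euclidean norm that dominates the Banach norm. For suitable $V$ and small $\rho,\kappa>0$, we have $f>c'$ and $D^2f(\mathbf e,\mathbf e)\le-2\kappa$ on $B_{3\rho}$ for all unit vectors $\mathbf e\in V$. Let $\chi$ be a continuous cut-off function that equals $1$ on $B_\rho$ and vanishes outside $B_{3\rho/2}$.

Given $\gamma$ and $\eta>0$, we define a \emph{move} in this chart. On $\gamma^{-1}(\overline{B_{2\rho}})$, let $\xi(y)\in V$ be the gradient of $f$ along $V$ at $\gamma(y)$. The map $-\xi/|\xi|$ sends the compact set $\{|\xi|\ge\eta\}$ to the unit sphere $S^m\subset V$. Since $\dim\Delta\le m$, it extends to a continuous map $\mathbf e:\Delta\to S^m$, and then $\langle\xi,\mathbf e\rangle\le\eta$. Slide $\gamma(y)$ in the direction $\mathbf e(y)$ through the distance $\tau=\rho\chi(\gamma(y))$. By Taylor's formula, $f$ changes by at most $\eta\tau-\kappa\tau^2$, and it never rises by more than $\eta\rho$ on the way.

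Cover $\mathcal C'$ by finitely many of the inner balls, say $U_i$ with radii $\rho_i$. Choose $d_1\le d$ so that the ball of radius $2d_1$ about any point of $\mathcal C'$ lies in some $U_i$. Perform the moves one after another, and let $\tau_i(y)$ be the distances. The total change of $f$ is at most $C\eta-\kappa\sum\tau_i^2$, where $C,\kappa>0$ do not depend on $\gamma$ or $\eta$. Take $\eta$ so small that $C\eta\le\theta$, and that all points starting at distance at least $d$ from $\Y$ remain in $\{f<c\}$. The latter is possible because $\Delta$ is compact.

Suppose that the track of some $y$ ends in $\{f\ge c\}$, within distance $d_1$ of a point $u\in\mathcal C$. Then $\kappa\sum\tau_i^2\le2\theta$. If $\theta$ is small, this forces $\tau_i<\rho_i$ for all $i$, and the track has length less than $d_1$. It starts within distance $d$ of $\Y$, so $u\in\mathcal C'$. The whole track then lies in some $U_i$, which gives $\tau_i=\rho_i$, a contradiction.

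So the moved map avoids the $d_1$-neighbourhood of $\mathcal C$ wherever $f\ge c$, and it satisfies $f\le c+2\theta$. For small $\theta$, the standard deformation lemma \cite[Theorem II.3.11]{StB} completes the proof.
\end{proof}

\section{Critical Points from Incompressible Families}\label{sec:crit}

Fix $m$. Let $\alpha(\mu)$ be the essentially smallest measurable majorant of $\mu\mapsto A(1/\mu)$, with $A$ as in Theorem \ref{thm:main}.

\subsection{Min-Max Construction}\label{sub:minmax}

Let $1<\mu'\le\mu''$, $r>0$ and $r'\ge0$. We consider a family $g$ in $\Dk^r_{\mu''}$, over a simplex $\Delta$, of one of the following types.
\begin{itemize}
\item[(i)] $g$ is a $j$-cell with $1\le j\le m$ that is not compressible in $\Dk^r_{\mu'}$.
\item[(ii)] $m\ge1$, $\Delta=I$, $g(0)$ is constant and $\A_{\mu''}(g(1))<0$.
\item[(iii)] $g$ is a $0$-cell that is not compressible in $\Dk^r_{\mu'}$, and $\A_{\mu'}\ge-r'$ on every disk joined to $g$ by a family in $\Dk^r_{\mu'}$.
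\end{itemize}
In cases (i) and (ii) we set $r'=0$.

Fix $p$. We reparametrize $g$ by Lemma \ref{lem:approx}(3), which changes no action. For all small $\varepsilon$ we then have $f_{\varepsilon,\mu''}\circ g<r$, and in case (ii) also $f_{\varepsilon,\mu''}(g(1))<0$. For $\mu\in[\mu',\mu'']$, let $\mathcal G_\mu$ be the set of continuous maps $\Delta\to X_p$ that are homotopic to $g$ in $\{f_{\varepsilon,\mu}<r\}$ relative to $\partial\Delta$. All these homotopies lie in $\{\A_{\mu'}<r\}$. Put
\[
M_\varepsilon(\mu)=\inf_{\gamma\in\mathcal G_\mu}\max_\Delta f_{\varepsilon,\mu}\circ\gamma .
\]
By \eqref{eq:mono}, the class $\mathcal G_\mu$ shrinks as $\mu$ increases, and $M_\varepsilon$ is nondecreasing.

\begin{lemma}\label{lem:level}
For each $\mu\in[\mu',\mu'']$ we have $-r'\le M_\varepsilon(\mu)<r$, and $f_{\varepsilon,\mu}\circ g<M_\varepsilon(\mu)$ on $\partial\Delta$. Moreover, there is $\rho>0$ such that $\norm{\nabla u}_{L^p}\ge\rho$ for every value $u$ of a map in $\mathcal G_\mu$ with $f_{\varepsilon,\mu}(u)\ge M_\varepsilon(\mu)$.
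\end{lemma}

\begin{proof}
In case (iii), the lower bound follows from Lemma \ref{lem:approx}(2), and the last assertion from Lemma \ref{lem:approx}(4). In cases (i) and (ii) it suffices to show $M_\varepsilon(\mu)>c_{\varepsilon,\mu}$. Suppose not. Since $\Delta$ is connected and $g(\partial\Delta)$ contains a constant map, (F2) shows that $\mathcal G_\mu$ has members on which $\norm{\nabla u}_{L^p}$ is uniformly as small as we wish. In case (i), Lemma \ref{lem:approx}(4) then compresses $g$. In case (ii), this contradicts $f_{\varepsilon,\mu}(g(1))<0$.
\end{proof}

\begin{prop}\label{prop:coercive}
Let $\mu>\max(1,\norm\omega)$. Suppose that some $j$-cell in $\Dk_\mu^r$ with $j\le m$ is not compressible in $\Dk^r_\mu$. Then for every $p$ and all small $\varepsilon$, the functional $f_{\varepsilon,\mu}$ has a nonconstant critical point of index at most $m$ at a level below $r$.
\end{prop}

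\begin{proof}
Here $\A_\mu\ge0$, so the cell is of type (i) or (iii) with $\mu'=\mu''=\mu$ and $r'=0$. Let $c=M_\varepsilon(\mu)$ and $\Y=\{\norm{\nabla u}_{L^p}\ge\rho\}$. If $\Y$ contained no critical point of index at most $m$ at level $c$, then Lemmas \ref{lem:deform} and \ref{lem:level} would push an almost optimal member of $\mathcal G_\mu$ below $c$ without leaving $\mathcal G_\mu$.
\end{proof}

\subsection{The Integrated Area Estimate}

\begin{prop}\label{prop:integral}
If there is a family of type \textup{(i)}, \textup{(ii)} or \textup{(iii)}, then $\int_{\mu'}^{\mu''}\alpha\,d\mu\le r+r'$.
\end{prop}

\begin{proof}
Let $M_\varepsilon$ be differentiable at $\mu\in(\mu',\mu'')$. For small $s>0$ choose $\gamma_s\in\mathcal G_{\mu+s}\subset\mathcal G_\mu$ with $f_{\varepsilon,\mu+s}\circ\gamma_s\le M_\varepsilon(\mu+s)+s^2$. Then $\max f_{\varepsilon,\mu}\circ\gamma_s\to M_\varepsilon(\mu)$ as $s\to0$. If $u$ is a value of $\gamma_s$ with $f_{\varepsilon,\mu}(u)\ge M_\varepsilon(\mu)$, then \eqref{eq:mono} gives, for small $s$,
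\[
E(u)\le\frac{M_\varepsilon(\mu+s)-M_\varepsilon(\mu)}s+s\le M'_\varepsilon(\mu)+\varepsilon .
\]
As in the previous proof, the closed set $\Y=\{E\le M_\varepsilon'(\mu)+\varepsilon,\ \norm{\nabla u}_{L^p}\ge\rho\}$ must contain a critical point of $f_{\varepsilon,\mu}$ of index at most $m$ at the level $M_\varepsilon(\mu)<r$.

Choose $\varepsilon_i\to0$ and put $\alpha_p=\liminf_iM'_{\varepsilon_i}$. By Lemma \ref{lem:level} and Fatou's lemma, $\int_{\mu'}^{\mu''}\alpha_p\le r+r'$. By (F3) and \eqref{eq:fatou}, we have $A(1/\mu)\le\alpha_p(\mu)$ for almost every $\mu$ with $p\le p(\mu)$. Now let $p_k\downarrow2$. Then $A(1/\mu)\le\liminf_k\alpha_{p_k}(\mu)$ almost everywhere, and Fatou's lemma gives the claim.
\end{proof}

\section{Contraction of Planar Slices}\label{sec:top}

\subsection{A Single Component}

The first lemma shows that one side of a moving disk can be held fixed at no cost. We use coordinates $(x,s)$ on $I^2$ and call $I\times\{0\}$ the bottom side.

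\begin{lemma}\label{lem:side}
Let $v_\tau$, $\tau\in I$, be a family of disks. There is a family $\tilde v_\tau$ with $\tilde v_0=v_0$ whose bottom side is independent of $\tau$, and which has the following properties. Each $\tilde v_\tau$ has the same action as some $v_{\tau'}$. The disk $\tilde v_1$ has the same action as $v_1$, and it takes values in $\K$ if $v_1$ does. The construction applies to families with further parameters, and it leaves a stationary constant map unchanged.
\end{lemma}

\begin{proof}
For $k,\tau\in I$ define a map on $I\times[0,4]$ by
\[
V_{k,\tau}(x,s)=\begin{cases}
v_0\big((1-ks)x,0\big),&0\le s\le1,\\
v_{(s-1)\tau}\big((1-k)x,0\big),&1\le s\le2,\\
v_\tau\big((1-k(3-s))x,0\big),&2\le s\le3,\\
v_\tau(x,s-3),&3\le s\le4 .
\end{cases}
\]
Its bottom side is that of $v_0$, and the first three pieces take values in $\K$. The first and third pieces factor through an interval. So does the second, provided that $\tau=0$ or $k=1$. In these cases $\A_\mu(V_{k,\tau})=\A_\mu(v_\tau)$.

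First pass from $v_0$ to $V_{0,0}(x,4s)$ through the disks $v_0(x,\max\{(1+l)s-l,0\})$, $0\le l\le3$, which all have the same action. Then follow $V_{k,\tau}(x,4s)$ as $(k,\tau)$ runs along the segments from $(0,0)$ to $(1,0)$ and from $(1,0)$ to $(1,1)$.
\end{proof}

Fix a square grid in $\R^2$. A \emph{block} is a connected finite union $Q$ of closed grid squares. The edges of these squares form a connected plane graph $\Gamma(Q)$. The \emph{faces} of $Q$ are the bounded components of $\R^2\setminus\Gamma(Q)$. A face is either an open square of $Q$ or a \emph{hole}, that is, a bounded component of $\R^2\setminus Q$.

Suppose that a number $r_U>0$ is given for each face $U$. We call a piecewise $C^1$ map $v:\widehat Q\to N$ \emph{$\mu$-admissible} if
\[
v(Q)\subset\K\qquad\text{and}\qquad\A_\mu(v;U)<r_U\ \text{ for every face }U .
\]

We order the faces as follows. Let $\Gamma_q=\Gamma(Q)$, where $q$ is the number of faces. If $\Gamma_i$ has a bounded face, choose one, $U_i$, that shares an edge $e_i$ with the unbounded face. Delete the interior of $e_i$ to obtain $\Gamma_{i-1}$. This graph is connected, and its bounded faces are those of $\Gamma_i$ other than $U_i$. Thus $\Gamma_0$ is a tree.

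Put $P_i=\widehat{\Gamma_i}$. Since $\Gamma_i$ is connected, $U_i$ is an open disk, and $e_i$ occurs exactly once in its boundary walk. Hence there is a PL map $\psi_i:I^2\to\overline{U_i}$ with three properties. It is an orientation preserving homeomorphism of the open square onto $U_i$. It maps the bottom side into $\Gamma_{i-1}$. It maps the union of the other three sides homeomorphically onto $e_i$. In other words, $P_i$ is obtained from $P_{i-1}$ by attaching a square along its bottom side.

\begin{lemma}\label{lem:block}
Let $v$ be a family of $\mu$-admissible maps on $\widehat Q$ over a simplex $\Delta$, whose members over $\partial\Delta$ are constant maps. Suppose that for each hole $U_i$, the cell $v\circ\psi_i$ is compressible in $\Dk_\mu^{r_{U_i}}$. Then $v$ is homotopic to a family of constant maps, through a family of $\mu$-admissible maps that is independent of time over $\partial\Delta$.
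\end{lemma}

\begin{proof}
We prove the assertion for $v|_{P_i}$ by induction on $i$. Admissibility on $P_i$ means that $\Gamma_i$ and the square faces among $U_1,\dots,U_i$ are mapped into $\K$, and that the bounds hold on $U_1,\dots,U_i$. For $i=0$, compose $v$ with a PL contraction of the tree.

For the inductive step, define a retraction $\pi_i:P_i\to P_{i-1}$ by $\pi_i(\psi_i(x,s))=\psi_i(x,0)$. We first deform $v$ to $v\circ\pi_i$ without changing it on $P_{i-1}$. This amounts to deforming $v\circ\psi_i$ through disks with a fixed bottom side.

If $U_i$ is a square, use $v\circ\psi_i(x,(1-\tau)s)$. These maps take values in $\K$, and their action does not increase, by \eqref{eq:pos}. If $U_i$ is a hole, apply Lemma \ref{lem:side} to a compression of $v\circ\psi_i$. This keeps the action below $r_{U_i}$ and ends with maps into $\K$, which we then deform as in the case of a square. In both cases nothing moves over $\partial\Delta$.

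Now take the homotopy on $P_{i-1}$ given by the induction hypothesis and compose it with $\pi_i$. On $\overline{U_i}$ the resulting maps take values in $\K$ and have zero action, so they are admissible.
\end{proof}

\subsection{Families of Slices}

Let $\mu_0\ge\mu_1\ge\dots\ge\mu_{m+1}>1$. Let $e(v)$ denote either $(\mu_0+\norm\omega)J(v)$, or $a_{\mu_0}(v)$ in the case $\mu_0>\norm\omega$. For both choices,
\[
e(v)\ge\max\{a_{\mu_0}(v),0\}.
\]
We shall use the following observation. If compact sets $C_i\subset\R^2$ converge in the Hausdorff metric to a subset of a compact set $C$, then
\begin{equation}\label{eq:usc}
\limsup_i\mathbf 1_{\widehat{C_i}}\le\mathbf 1_{\widehat C}.
\end{equation}
Indeed, a point outside $\widehat C$ is joined to infinity by a path at positive distance from $C$.

\begin{prop}\label{prop:top}
Let $(F,Z)$ be a planar slicing with $m$ parameters, and let $b>\sup_{t,C}\int_{\widehat C}e(F_t)$. Then at least one of the following statements is false.
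\begin{itemize}
\item[$(\mathrm C_0)$] For $0<r<b$, every disk $v\in\Dk^r_{\mu_0}$ with $\int e(v)<b$ is compressible in $\Dk^r_{\mu_1}$.
\item[$(\mathrm C_j)$] \textup{(}$1\le j\le m$\textup{)} For $0<r<b$, every $j$-cell in $\Dk^r_{\mu_j}$ is compressible in $\Dk^r_{\mu_{j+1}}$.
\end{itemize}
\end{prop}

\begin{proof}
Assume that all of them hold. Choose a closed cube $T\subset\R^m$ and a closed square $B\subset\R^2$ such that $Z$ lies in the interior of $T\times B$.

\medskip\noindent\textbf{Step 1.} \emph{There is a smooth map $G$ that agrees with $F$ on $Z$, sends a neighbourhood of $Z$ into $\K$, and satisfies $\sup_{t,C}\int_{\widehat C}e(G_t)<b$.}

Let $\varphi:[0,\infty)\to I$ be smooth, with $\varphi=0$ on $[0,1]$ and $\varphi=1$ on $[2,\infty)$. For small $\rho>0$ define $\Pi_\rho:N\to N$ near $\K$ by $\Pi_\rho(\exp\xi)=\exp(\varphi(|\xi|/\rho)\xi)$, where $\xi$ is normal to $\K$, and as the identity elsewhere. In Fermi coordinates, $d\Pi_\rho$ is block diagonal. Its tangential block is the identity, and its normal block is bounded independently of $\rho$.

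Let $\rho_i\to0$ and $t_i\to t$. The derivative of $\Pi_{\rho_i}\circ F_{t_i}$ converges to that of $F_t$ at every point $x$ with $F_t(x)\notin\K$. It also does so at almost every other point, because $dF_t$ is tangent to $\K$ almost everywhere on $F_t^{-1}(\K)$. By dominated convergence, $e(\Pi_\rho\circ F_t)\to e(F_t)$ in $L^1(B)$, uniformly for $t\in T$. Take $G=\Pi_\rho\circ F$ with $\rho$ small.

\medskip\noindent\textbf{Step 2.} \emph{Blocks and allowances.}

Take a grid of mesh $\delta$ in $\R^2$, and triangulate $T$ by closed simplices of diameter at most $\delta$. For a simplex $\sigma$, let $Q_\sigma$ be the union of the grid squares that meet $Z_t$ for some $t$ in some simplex containing $\sigma$. Then
\[
\sigma'\subset\sigma\ \Longrightarrow\ Q_\sigma\subset Q_{\sigma'} .
\]
The polyhedron $Z^\delta=\bigcup_\sigma\sigma\times Q_\sigma$ contains $Z$, and $G(Z^\delta)\subset\K$ if $\delta$ is small.

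Let $e_\sigma$ be the step function on $\R^2$ whose value on a grid square $S$ is $\delta+\max_{\sigma\times S}e(G_t)(x)$. For a component $Q$ of $Q_\sigma$ and a face $U$ of the block $Q$, set
\[
r_U=\int_Ue_\sigma\,dx>0 .
\]
These numbers define admissibility for the pair $(\sigma,Q)$. The other components of $Q_\sigma$ play no role in this definition, even if they lie in holes of $Q$. For $t\in\sigma$, the map $G_t|_{\widehat Q}$ is $\mu_0$-admissible.

We claim that for small $\delta$,
\begin{equation}\label{eq:budget}
\int_{\widehat Q}e_\sigma\,dx<b\qquad\text{for all pairs }(\sigma,Q).
\end{equation}
Otherwise there are $\delta_i\to0$ and pairs $(\sigma_i,Q_i)$ violating \eqref{eq:budget}. Along a subsequence, $\sigma_i$ shrinks to a point $t$ and $Q_i$ converges to a connected subset of $Z_t$. This subset lies in one component $C$. The functions $e_{\sigma_i}$ converge uniformly on $B$ to $e(G_t)$. So \eqref{eq:usc} and Fatou's lemma give $b\le\int_{\widehat C}e(G_t)$, contrary to Step 1. We fix $\delta$ such that \eqref{eq:budget} holds and $G(Z^\delta)\subset\K$.

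\medskip\noindent\textbf{Step 3.} \emph{Restriction preserves admissibility.}

Let $\sigma'\subset\sigma$, let $Q$ be a component of $Q_\sigma$, and let $Q'$ be the component of $Q_{\sigma'}$ that contains it. Then $\widehat Q\subset\widehat{Q'}$ and $\Gamma(Q)\subset\Gamma(Q')$. Hence each face $U$ of $Q$ is, up to a null set, a disjoint union of faces $U'$ of $Q'$. Also $e_{\sigma'}\le e_\sigma$. If $v$ is $\mu$-admissible for $(\sigma',Q')$, it follows that
\[
\A_\mu(v;U)=\sum_{U'\subset U}\A_\mu(v;U')<\int_Ue_{\sigma'}\,dx\le\int_Ue_\sigma\,dx .
\]
So $v|_{\widehat Q}$ is $\mu$-admissible for $(\sigma,Q)$.

\medskip\noindent\textbf{Step 4.} \emph{Induction over the skeleta.}

A \emph{$\mu$-system} assigns to each pair $(\sigma,Q)$ a family $v_{\sigma,Q}:\sigma\times\widehat Q\to N$ of $\mu$-admissible maps, in such a way that
\[
v_{\sigma,Q}=v_{\sigma',Q'}\ \text{ on }\sigma'\times\widehat Q\qquad\text{whenever }\sigma'\subset\sigma\text{ and }Q\subset Q' .
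\]
Restricting each $v_{\sigma,Q}$ to $\sigma\times Q$ gives a well defined continuous map $Z^\delta\to\K$. A homotopy of systems gives a homotopy of these maps. The restrictions of $G$ form a $\mu_0$-system.

Let $0\le j\le m$. Suppose that we have a $\mu_j$-system in which $v_{\sigma,Q}$ is a family of constant maps whenever $\dim\sigma<j$. For $j=0$ we take the system given by $G$. If $\dim\sigma=j$, the members of $v_{\sigma,Q}$ over $\partial\sigma$ are constant. By \eqref{eq:budget} and $(\mathrm C_j)$, the hypothesis of Lemma \ref{lem:block} holds with $\mu=\mu_{j+1}$. For $j=0$ we also use that the disks $G_t\circ\psi_i$ satisfy $\int e<b$, again by \eqref{eq:budget}. So we can deform each such $v_{\sigma,Q}$ to a family of constant maps, keeping everything over the $(j-1)$-skeleton fixed.

We extend these homotopies to the simplices $\sigma$ of dimension greater than $j$, in order of dimension. For a pair $(\sigma,Q)$, restriction already defines a family over $(\sigma\times\{0\})\cup(\partial\sigma\times I)$. It is $\mu_{j+1}$-admissible by Step 3. Compose it with a PL retraction of $\sigma\times I$ onto this set. The result is a homotopy of $\mu_{j+1}$-systems, which completes the inductive step.

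After the step $j=m$, we have deformed $G:Z^\delta\to\K$ to a map that is constant on $\{t\}\times Q$ for every pair $(\sigma,Q)$ and every $t\in\sigma$. Form a complex $\mathcal R$ by taking one copy of $\sigma$ for each pair $(\sigma,Q)$ and gluing its face $\sigma'$ to the copy belonging to $(\sigma',Q')$. The final map factors continuously through $\mathcal R$, and $\dim\mathcal R\le m$. Since $G=F$ on $Z\subset Z^\delta$, the map $F_*$ vanishes on $H_{m+1}(Z;\mathbb Z_2)$. This contradicts the definition of a planar slicing.
\end{proof}

\section{Existence of Disks with Bounded Area and Morse Index}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

(1) Let $\mu=1/\lambda$ and fix $p\le p(\mu)$. Choose $b_i\downarrow\mu w_\lambda$. Apply Proposition \ref{prop:top} with $e=a_\mu$, $b=b_i$ and all $\mu_j$ equal to $\mu$. It gives some $r<b_i$ and a cell in $\Dk_\mu^r$, of dimension at most $m$, that is not compressible there. By Proposition \ref{prop:coercive}, there are $\varepsilon_i\to0$ and nonconstant critical points $u_i$ of $f_{\varepsilon_i,\mu}$ of index at most $m$ with
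\[
(\mu-\norm\omega)E(u_i)\le f_{\varepsilon_i,\mu}(u_i)<b_i .
\]
The conclusion follows from (F3) and \eqref{eq:fatou}.

(2) We first treat $m\ge1$. Fix $\mu_0>1$ and $b>(\mu_0+\norm\omega)w_0$. We claim that
\begin{equation}\label{eq:claim}
\int_1^{\mu_0}\alpha\,d\mu\le(m+4)b .
\end{equation}
Suppose not. Then \eqref{eq:claim} also fails for a bounded truncation of $\alpha$. So we can choose $\mu_0>\mu_1>\dots>\mu_{m+1}>1$ with
\begin{equation}\label{eq:split}
\int_{\mu_1}^{\mu_0}\alpha>2b,\qquad\int_1^{\mu_1}\alpha>2b,\qquad\int_{\mu_{j+1}}^{\mu_j}\alpha>b\quad(1\le j\le m).
\end{equation}
Take $e=(\mu_0+\norm\omega)J$. By Proposition \ref{prop:integral} for type (i), the last inequality implies $(\mathrm C_j)$ for $1\le j\le m$. Hence $(\mathrm C_0)$ is false. So there are $r<b$ and a disk $v\in\Dk^r_{\mu_0}$ that is not compressible in $\Dk^r_{\mu_1}$ and satisfies
\begin{equation}\label{eq:small}
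(\mu_0+\norm\omega)\Area(v)<b .
\end{equation}
By Proposition \ref{prop:integral} and the first inequality in \eqref{eq:split}, $v$ is not of type (iii) with $r'=b$. Thus a family in $\Dk^r_{\mu_1}$ joins $v$ to a disk $v'$ with $\A_{\mu_1}(v')<-b$.

We now construct a path of disks, parametrized by $I\times[-1,1]$, from a constant map to a disk of negative action. First follow $v(\tau x,1)$, and then $v(x,1-\tau(1-|s|))$, for $0\le\tau\le1$. The $\omega$-terms of the two halves cancel, so $\A_{\mu_1}\le2\mu_1\Area(v)<2b$ along the way. We arrive at $v(x,|s|)$. Its lower half has action less than $b$, by \eqref{eq:small}. Keep that half fixed, and deform the upper half by applying Lemma \ref{lem:side} to the family from $v$ to $v'$. The total action stays below $2b$ and ends below $0$.

This path is of type (ii) in $\Dk_{\mu_1}^{2b}$. Proposition \ref{prop:integral} gives $\int_{\mu'}^{\mu_1}\alpha\le2b$ for every $\mu'\in(1,\mu_1)$. This contradicts \eqref{eq:split} and proves \eqref{eq:claim}. Letting $b$ decrease and using Fubini's theorem, we obtain
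\begin{align*}
\int_0^1A\,d\lambda=\int_1^\infty\frac{\alpha(\mu)}{\mu^2}\,d\mu&=\int_1^\infty\frac2{\nu^3}\int_1^\nu\alpha\,d\mu\,d\nu\\
&\le(m+4)w_0\int_1^\infty\frac{2(\nu+\norm\omega)}{\nu^3}\,d\nu=(m+4)(2+\norm\omega)w_0 .
\end{align*}

The mountain pass of type (ii) may have index one. For $m=0$, which is the classical case of a loop that is essential in $\K$ and contractible in $N$, part (2) is therefore asserted with index at most $1$ in the definition of $A$. With that reading the same proof applies. This case is not used below.\qed

\subsection{Proof of Theorem \ref{thm:euclid}}

Let $\eta>0$. By \cite[Lemma 5.2.1]{GZ}, there is a compactly supported form $\tilde\omega$, independent of $\lambda$, that agrees with $\omega$ near $\overline{\Omega'}$. It is a cut-off function times the pullback of $\omega$ by a $1$-Lipschitz map into an arbitrarily small neighbourhood of $\overline{\Omega'}$. So we may assume $\norm{\tilde\omega}\le\norm\omega+\eta$. For every $\lambda\in(0,1)$, the functional $E^{\lambda\tilde\omega}$ has no nonconstant critical spheres in $\R^n$, and all its critical disks with boundary on $\Su$ lie in $\overline{\Omega'}$ \cite[Proposition 5.2.2 and Section 6.2, Step 3]{GZ}. The sets $\widehat C$ lie in $\overline{\Omega'}$ by convexity, so $w_\lambda$ is the same for $\omega$ and $\tilde\omega$.

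Choose $\rho$ such that $\overline{\Omega'}\cup\operatorname{supp}\tilde\omega\subset B^n_\rho$. For $\ell>\rho$, regard $\Su$ and $\tilde\omega$ as data on the flat torus $N=\R^n/2\ell\mathbb Z^n$. Since $H_{n-1}(\Su;\mathbb Z_2)\ne0$, the covering map and $Z=\Su$ form a planar slicing with $m=n-2\ge1$.

Let $u$ be a critical disk or sphere in $N$ of area less than $\pi(\ell-\rho)^2$, and lift it to $\R^n$. Outside the translates of $B_\rho^n$, the lift is a branched minimal surface without boundary. It meets one of these translates, since $\R^n$ contains no minimal sphere. We may assume that this translate is $B_\rho^n$. The lift cannot reach the boundary of the cube $[-\ell,\ell]^n$. Indeed, such a point is at distance at least $\ell-\rho$ from all the translates, and the monotonicity formula would give area at least $\pi(\ell-\rho)^2$. So the lift is critical for $E^{\lambda\tilde\omega}$ on $\R^n$. It is therefore a $\lambda H$-disk in $\overline{\Omega'}$, and it has the same index as $u$.

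For (1), take $\eta$ so small that $\lambda\norm{\tilde\omega}<1$. The solution given by Theorem \ref{thm:main}(1) has area at most $w_\lambda/(1-\lambda\norm{\tilde\omega})$, so the above applies for large $\ell$. For (2), Theorem \ref{thm:main}(2) gives
\[
\int_0^1\min\{A(\lambda),\pi(\ell-\rho)^2\}\,d\lambda\le(n+2)(2+\norm\omega+\eta)\,w_0 .
\]
Let $\ell\to\infty$, and then $\eta\to0$.\qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:min}]
Apply Theorem \ref{thm:euclid}(1) with $\omega=0$ and $\Omega'$ a large ball. It gives a disk of area at most $w_0$.

In case (1), $w_0\le\pi R^2$. By \eqref{eq:usc}, the supremum defining $w_0$ is attained by some component $C$. If $w_0=\pi R^2$, the closed set $\widehat C$ is all of $\overline{B^2_R}$. Hence $C$ contains $\partial B^2_R$.

In case (2), center the body at the origin and let $\varrho$ be its radial function. Write $\langle\cdot\rangle$ for the mean over the unit sphere. The mean area of the central $2$-dimensional sections is
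\[
\pi\langle\varrho^2\rangle\le\pi\langle\varrho^n\rangle^{2/n}=\pi R^2 .
\]
So some central section has area at most $\pi R^2$. By the Brunn--Minkowski inequality and central symmetry, no parallel section is larger. For the corresponding splitting of $\R^n$, each $\widehat C$ lies in such a section, and so $w_0\le\pi R^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
Use coordinates $y=(t,x)\in\R^{n-2}\times\R^2$ in which the metric is $4|dy|^2/(1+\kappa|y|^2)^2$, with $\kappa=\pm1$, and the ball is $\{|y|\le\rho\}$. Here $\rho<1$ if $\kappa=-1$. The section of the ball at $t$ has area
\[
\frac{4\pi(\rho^2-|t|^2)}{(1+\kappa|t|^2)(1+\kappa\rho^2)} .
\]
This is largest at $t=0$, where the section is a totally geodesic disk of radius $R$.

For $\kappa=1$, apply Theorem \ref{thm:main}(1) with $N=S^n$ and $\omega=0$. The solution has area at most $2\pi(1-\cos R)<4\pi$. By the Gauss equation and the Gauss--Bonnet formula, every branched minimal sphere in $S^n$ has area at least $4\pi$. So the solution is a disk. Every closed hypersurface of $S^n$ lies in a ball of some radius $R<\pi$.

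For $\kappa=-1$, embed a slightly larger ball isometrically in a closed hyperbolic $n$-manifold $N$. Such a manifold exists by \cite{Bo} and residual finiteness. Extend the coordinate map from $\{|y|\le\rho\}$ to a smooth map $\R^n\to N$, and apply Theorem \ref{thm:main}(1). There are no minimal spheres in $N$. The disk lifts to hyperbolic space, with its boundary on a single translate of $\Su$.
\end{proof}

\end{document}
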